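# Dispersion outside ellipsoids and generic convex obstacles in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet wave and Schrödinger equations outside a smooth strictly convex obstacle in $\mathbb R^d$, $d\ge3$. Outside a ball, the Poisson–Arago spot is known to cost $(d-3)/3$ derivatives in the dispersive estimates. For a general obstacle we bound the loss from above and below in terms of the caustics of its shadows. For an ellipsoid the exact loss is $(m-1)/3$, where $m$ is the largest multiplicity among the $d-2$ middle semi-axes. In every dimension, the Euclidean estimates hold, globally in time and at all frequencies, for a nonempty open set of obstacles. They hold for a generic obstacle if and only if $d\le4$. In large dimension, the largest loss that survives perturbation has order $\sqrt d$.

## 1. Introduction

Let $\mathcal O_d$, $d\ge3$, be the set of compact convex bodies in $\mathbb R^d$ whose boundary is smooth with positive definite second fundamental form. We give it the $C^\infty$ topology. For $\Theta\in\mathcal O_d$ put $\Gamma=\partial\Theta$ and $\Omega=\mathbb R^d\setminus\Theta$, and let $\Delta$ be the Dirichlet Laplacian on $\Omega$. We are interested in the pointwise decay of solutions of
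$$(\partial_t^2-\Delta)u=0,\qquad (i\partial_t+\Delta)v=0 .$$
We say that *dispersion holds with loss $\beta\ge0$* if, for every $\chi\in C_0^\infty((\frac12,2))$, uniformly in $0<h\le1$ and $t\ne0$,
$$\|\chi(h\sqrt{-\Delta})e^{it\sqrt{-\Delta}}\|_{L^1\to L^\infty}\lesssim h^{-\beta}\,h^{-d}(1+|t|/h)^{-\frac{d-1}2},\tag{1.1}$$
$$\|\chi(h\sqrt{-\Delta})e^{it\Delta}\|_{L^1\to L^\infty}\lesssim h^{-\beta}\,|t|^{-d/2}.\tag{1.2}$$
The loss is *at least $\beta$* if both estimates fail for every smaller exponent. *Euclidean dispersion* means that (1.1) holds with $\beta=0$ for all $h>0$, and that $\|e^{it\Delta}\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$.

Strichartz estimates without loss outside such obstacles are due to Smith and Sogge [SS] for waves and to Ivanovici [I1] for Schrödinger. Their proofs avoid dispersion. Ivanovici and Lebeau [IL] announced Euclidean dispersion for $d=3$. They also discovered that outside a ball the loss is at least $(d-3)/3$: rays from a source at distance $h^{-1/3}$ graze the ball and meet in phase behind it. Both results are proved for the ball in [I2], and the cylinder in $\mathbb R^3$ is treated in [II].

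This leaves open whether any $\Theta\in\mathcal O_d$ has Euclidean dispersion when $d\ge4$. In [I2, Remark 1.7], losses are anticipated in higher dimensions both for ellipsoids and for generic strictly convex obstacles. We settle both cases.

**Theorem 1.1.** *Let $\Theta\subset\mathbb R^d$ be an ellipsoid with semi-axes $a_1\le\dots\le a_d$, and let $m$ be the largest multiplicity in the list $a_2,\dots,a_{d-1}$.*

1. *Dispersion holds with loss $(m-1)/3$ for all obstacles in a neighborhood of $\Theta$. If $m=1$, all these obstacles have Euclidean dispersion.*
2. *If $m\ge2$, the loss outside $\Theta$ is at least $(m-1)/3$.*

**Theorem 1.2.**

1. *Euclidean dispersion holds on all of $\mathcal O_3$, and on an open dense subset of $\mathcal O_4$.*
2. *For every $d\ge5$, the loss is at least $1/36$ on a nonempty open subset of $\mathcal O_d$.*
3. *Dispersion holds with loss $\sqrt{2d}/3$ on an open dense subset of $\mathcal O_d$. If $\sqrt{2d}>9$, the loss is at least $\sqrt{2d}/9-1$ on a nonempty open subset.*

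The ball has $m=d-2$, so the exponent of [IL, I2] is optimal. The obstacles with a loss are never dense, and they have interior points exactly when $d\ge5$. In those dimensions the ball is a limit both of stably lossless obstacles and of obstacles with a stable loss.

Both theorems follow from a geometric criterion. For $e\in\mathbb S^{d-1}$, the *shadow* $D_e$ is the orthogonal projection of $\Theta$ on $e^\perp$. The relevant phases are
$$\partial D_e\ni w\longmapsto|w-p|^2,\qquad p\in e^\perp .\tag{1.3}$$
They have a degenerate critical point exactly when $p$ lies on the evolute of $\partial D_e$.

**Definition 1.3.** A smooth real function $\phi$ has *uniform decay $\gamma$* at $w_0$ if the following holds. For every smooth finite-dimensional family $\phi_\epsilon$ with $\phi_0=\phi$, there are $C$, $N$ and a neighborhood $U$ of $w_0$ such that, for small $\epsilon$,
$$\Big|\int e^{i\mu\phi_\epsilon}a\,dw\Big|\le C\mu^{-\gamma}\|a\|_{C^N},\qquad \mu>0,\ a\in C_0^\infty(U).\tag{1.4}$$

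**Theorem 1.4.** *Let $\Theta\in\mathcal O_d$.*

1. *Let $0\le\gamma\le\frac{d-3}2$, and assume that all the functions (1.3) have uniform decay $\gamma$ at every point. This is an open condition on $\Theta$. It implies dispersion with loss $(d-3-2\gamma)/3$, and Euclidean dispersion if $\gamma=\frac{d-3}2$.*
2. *Let $w_0\in\partial D_e$ have outer normal $\nu_0$, and let $p_0=w_0-\ell\nu_0$ with $\ell>0$. Write $\partial D_e$ as a graph over its tangent plane at $w_0$. Assume that, in some linear coordinates $u_1,\dots,u_{d-2}$ on this plane and for some $\kappa_j\in[0,\frac12]$,*
$$\big||w-p_0|^2-\ell^2\big|\lesssim\sum_{\kappa_j>0}|u_j|^{1/\kappa_j}\quad\text{near }w_0 .$$
*Then the loss is at least $(d-3-2\sum\kappa_j)/3$, provided this number is positive.*

The hypothesis of (1) is empty for $\gamma=0$. For $d=3$ we thus recover the statement announced in [IL].

The use of Kirchhoff's formula and the distance $h^{-1/3}$ come from [IL, I2]. We use the diffraction theory of Melrose and Taylor, recalled in Section 2.2, and Duistermaat's uniform estimates for simple singularities [D]. The rescaling in Lemma 6.3 follows the method of [D] and of Colin de Verdière [CdV]. Singularities of distance functions play a similar role in Popov's work [P] on Fourier inversion for indicator functions.

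In Section 2 we split the spectral measure into a part that disperses as in $\mathbb R^d$ and an integral over the apparent contour. Section 3 proves Theorem 1.4. Sections 4 and 5 deduce Theorems 1.1 and 1.2. The Appendix concerns Airy functions and uniform decay.

## 2. A global parametrix for the spectral measure

We put $n=d-1$ and place the origin inside $\Theta$. Let $\nu$ be the outer normal to $\Gamma$, and $\mathrm{II}=d\nu>0$. The integer $N$ is always arbitrary.

Let $G(x,y,\tau)$ be the kernel of $(-\Delta-(\tau+i0)^2)^{-1}$. By Stone's formula,
$$F(\sqrt{-\Delta})(x,y)=\frac2\pi\int_0^\infty F(\tau)\,\tau^{d-1}\big(\tau^{2-d}\operatorname{Im}G(x,y,\tau)\big)\,d\tau.\tag{2.1}$$
The free kernel is $G_0=\tau^{d-2}e^{i\tau|x-y|}g_0(\tau|x-y|)$. Here $(\varrho\partial_\varrho)^jg_0(\varrho)$ is $O(\varrho^{2-d})$ for $\varrho\le1$ and $O(\varrho^{-n/2})$ for $\varrho\ge1$.

We work on intervals $\tau\in[\lambda/4,4\lambda]$. A *symbol of size $B$* is a function that is $O(B)$ together with all its derivatives along specified vector fields, which always include $\lambda\partial_\tau$. "At scale $l$" in a variable $s$ refers to the field $l\partial_s$.

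### 2.1. Admissible kernels

The *mass* of a representation $f(\tau)=\int e^{i\tau\psi(u)}a(u,\tau)\,du$, over any measure space, is
$$\int\max_{j\le d}\sup_\tau|\lambda^j\partial_\tau^ja(u,\tau)|\,du .$$
For $T\ge0$, we call $f$ *$T$-admissible* if it has a representation whose mass, computed with the weight $(1+\lambda|\psi|/(1+\lambda T))^d$, is $O((1+\lambda T)^{-n/2})$. The weight is bounded when $|\psi|\lesssim T$.

A kernel is *admissible* if, uniformly in $x,y,\lambda$, it is a sum of boundedly many $T_j$-admissible terms, with $T_j=T_j(x,y)$ independent of $\lambda$. For instance, $\tau^{2-d}\operatorname{Im}G_0=c\int_{\mathbb S^{n}}e^{i\tau(x-y)\cdot\omega}d\omega$ is $|x-y|$-admissible.

**Lemma 2.1.** *The contribution of an admissible kernel to (2.1) satisfies Euclidean dispersion.*

*Proof.* Consider one term $e^{i\tau\psi}a(\tau)$ of mass one, cut off to $\tau\sim\lambda$. For the wave flow it contributes
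$$O\big(\lambda^d(1+\lambda|t+\psi|)^{-d}\big)\lesssim\lambda^d(1+\lambda|t|)^{-n/2}(1+\lambda|\psi|)^{n/2}.$$
Integrating in $u$ gives (1.1) with $\beta=0$.

For the Schrödinger flow it contributes $O(\lambda^d(1+|t|\lambda^2)^{-d})$, unless $|t|\lambda^2\ge1$ and $|\psi|\sim|t|\lambda$. In that case van der Corput's lemma gives $O(|t|^{-d/2}(|t|\lambda^2)^{n/2})$. Integrating in $u$, we get the bound
$$\lambda^d(1+|t|\lambda^2)^{-d}+|t|^{-d/2}X^{n/2}(1+X)^{-d},\qquad X=\frac{|t|\lambda^2}{1+\lambda T}.$$
Since $X$ at least doubles when $\lambda$ doubles, the sum over dyadic $\lambda$ is $O(|t|^{-d/2})$. ∎

**Lemma 2.2.** *Let $a$ be a symbol of size one supported in a fixed ball of $\mathbb R^j$. Let $\lambda\psi=\mathrm{const}+M\tilde\psi$, with $\tilde\psi$ bounded in $C^\infty$. Then $\int e^{i\tau\psi}a\,du$ has a representation with the same phase and with mass*

- *(a) $O((1+M)^{-N})$, if $|\nabla\tilde\psi|\gtrsim1$;*
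- *(b) $O((1+M)^{-j/2})$, if $|\nabla\tilde\psi|+|\det\tilde\psi''|\gtrsim1$. Here each $u$-derivative of $a$ may cost a factor $(1+M)^{1/2}$.*

*Proof.* Assume $M\ge1$ and integrate by parts with $(1+\frac\tau\lambda M|\nabla\tilde\psi|^2)^{-1}(1-i\nabla\tilde\psi\cdot\nabla)$. In the variable $M^{1/2}u$, the vector $M^{1/2}\nabla\tilde\psi$ has bounded derivatives. So the new amplitude is $O((1+M|\nabla\tilde\psi|^2)^{-N})$, and we integrate this bound. ∎

The rest of the section proves the following result. We write $\mathcal C_y=\{z\in\Gamma:(z-y)\cdot\nu=0\}$ for the apparent contour from $y$, and $\Phi(z)=|x-z|+|z-y|$.

**Proposition 2.3.** *After exchanging $x$ and $y$ if necessary, $\tau^{2-d}\operatorname{Im}G$ is the sum of an admissible kernel and of $\operatorname{Im}\mathcal P$, where*
$$\mathcal P=(\lambda T)^{-n/2}\mu^{\frac{d-3}2}\int_{\mathcal C_y}e^{i\tau\Phi(w)}A(w,\tau)\,dw,\qquad T=|y|,\quad L=|x|,\quad \mu=\frac\lambda L .\tag{2.2}$$
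*The amplitude $A$ is a symbol in $(w,\tau)$ of size $(1+Z)^{-N}$, with $Z=\lambda^{1/3}/L$. The term $\mathcal P$ occurs only when all of the following hold: $\lambda$ is large; $\operatorname{dist}(y,\Theta)\gtrsim1$; $L\lesssim\min(T,\lambda)$; and the directions of $z-y$ and $x-z$ differ by $O(1/L)$ for $z\in\Gamma$.*

### 2.2. Known results on diffraction

Until Section 2.5, $\lambda$ is large, and *negligible* means $O(\lambda^{-\infty})$.

**(D1) Propagation** [MS, V]. The cut-off resolvent and its $\tau$-derivatives are polynomially bounded. The wave front set of an outgoing solution lies on the forward rays issued from its data. Rays reflect at $\Gamma$, and tangent rays continue straight on. By interpolation, negligible remainders in $\operatorname{Im}G$ have negligible $\tau$-derivatives.

**(D2) The corrected Kirchhoff approximation** [MT1, §9]. Let $u(x,\omega,\tau)$ be the total field with incident wave $e^{i\tau x\cdot\omega}$, and put $s=-\omega\cdot\nu(z)$. Near $s=0$,
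$$V:=\tau^{-1}e^{-i\tau z\cdot\omega}\partial_\nu u\sim\sum_{j,l\ge0}\tau^{-\frac13-\frac{2j}3-l}\,b_{jl}(z,\omega)\,\Psi^{(j)}(\tau^{1/3}\tilde s).$$
The $b_{jl}$ are smooth, and $\tilde s$ is a smooth positive multiple of $s$. The function $\Psi$ is a classical symbol of order one at $+\infty$ and decreases rapidly at $-\infty$. The expansion may be differentiated. Away from $s=0$, $V$ is given by geometrical optics. In particular $V=-2is_++O(\tau^{-1/3})$.

**(D3) The glancing parametrix** [MT2, Z]; see [G] for a semiclassical account. Use normal coordinates $x=(x',x_d)$, with $x_d>0$ in $\Omega$, and let $\eta=(\alpha,\xi)\in\mathbb R\times\mathbb R^{n-1}$ be small. Near a glancing point there are smooth functions $\theta(x,\eta)$ and $\zeta=-\alpha-c(x,\eta)x_d$, and classical symbols $a,b$, defined on both sides of $\Gamma$, with these properties:

- $c>0$, $a$ is elliptic, and $b|_\Gamma=0$;
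- $\theta_0=\theta|_\Gamma$ satisfies $\det\partial_{x'}\partial_\eta\theta_0\ne0$;
- the equations $|\nabla\theta|^2-\zeta|\nabla\zeta|^2=1$ and $\nabla\theta\cdot\nabla\zeta=0$ hold in $\zeta\le0$, and to infinite order on $\Gamma$.

For a solution $F$ of Airy's equation put
$$m_F=e^{i\tau\theta}\big(aF(\tau^{2/3}\zeta)+\tau^{-1/3}bF'(\tau^{2/3}\zeta)\big).$$
Then $(\Delta+\tau^2)m_F$ has the same form, with coefficients that vanish, modulo $O(\tau^{-\infty})$, in $\zeta\le0$ and to infinite order on $\Gamma$.

Let $A_\pm(z)=\mathrm{Ai}(e^{\pm2\pi i/3}z)$, and let $Jf=\tau^{n/2}\int e^{i\tau\theta_0}af\,d\eta$. For data microlocalized near the glancing point, the outgoing and incoming Poisson operators $P^\pm$ satisfy, locally and modulo negligible terms,
$$P^\pm Jf=\tau^{n/2}\int\frac{m_{A_\pm}(x,\eta)}{A_\pm(-\tau^{2/3}\alpha)}f(\eta)\,d\eta .\tag{2.3}$$

### 2.3. The case where one point is away from the boundary

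Let $c_0>0$ be the constant fixed in Section 2.4, and suppose that one of the two points is at distance at least $c_0$ from $\Theta$. By symmetry we may assume $\operatorname{dist}(y,\Theta)\ge c_0$ and $|x|\lesssim|y|=T$.

**Geometry.** For $z\in\Gamma$ set
$$R=|z-y|,\quad r=|x-z|,\quad e_1=\frac{z-y}R,\quad e_2=\frac{x-z}r,$$
$$k=e_1-e_2,\quad s=-e_1\cdot\nu,\quad q=-k\cdot\nu .$$
Then $r\lesssim R\sim\Phi\sim T$ and $e_2\cdot\nu=q-s$. The part of $\Gamma$ lit from $y$ is $\{s>0\}$.

Let $\Pi_i$ be the projection on $e_i^\perp$, and let $Y=e_1+s\nu$ be the tangential part of $e_1$. On $\Gamma$ we have $\nabla\Phi=k+q\nu$. Since $k\cdot e_1=|k|^2/2$,
$$Y\Phi=\tfrac12|k|^2-sq=\tfrac12|\nabla\Phi|^2+\tfrac12q(q-2s),\tag{2.4}$$
$$\operatorname{Hess}\Phi(U,U)=\frac{|\Pi_1U|^2}R+\frac{|\Pi_2U|^2}r+q\,\mathrm{II}(U,U).\tag{2.5}$$
Also $Ys=-\mathrm{II}(Y,Y)-s(1-s^2)/R\sim-1$ for small $s$. Near $\mathcal C_y$ we can therefore use coordinates $(s,w)$, with $w\in\mathcal C_y$ constant along $Y$.

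**Kirchhoff's formula.** The directions from $y$ to $\Theta$ lie uniformly inside a hemisphere. Choose $\chi_y(\omega)$ equal to one near them and supported in that hemisphere. For $z$ near $\Theta$, stationary phase gives
$$G_0(z,y)=c\tau^{d-2}\int\chi_y(\omega)e^{i\tau(z-y)\cdot\omega}d\omega+O((\tau T)^{-\infty}).$$
We insert (D2) and apply stationary phase in $\omega$. Each derivative of $V$ costs at most $\sigma^{-1}$, where $\sigma=|s|+\lambda^{-1/3}$. Successive terms therefore gain $(\lambda R\sigma^2)^{-1}\lesssim\lambda^{-1/3}$. We obtain $\partial_\nu G(z,y)=(\tau/R)^{n/2}e^{i\tau R}v$, with
$$|(\lambda\partial_\tau)^i\partial_s^j\partial_w^lv|\lesssim\sigma^{1-j}(1+\lambda^{1/3}s_-)^{-N},\qquad v=c_ds_++O(\lambda^{-1/3}),\quad c_d\ne0 .\tag{2.6}$$
Away from $s=0$, $v$ is a symbol of size one for $s>0$ and is negligible for $s<0$. Green's formula now gives
$$\tau^{2-d}(G-G_0)=-(\tau T)^{-n/2}\,\mathcal J,\qquad\mathcal J=\tau^n\int_\Gamma e^{i\tau\Phi}g_0(\tau r)(T/R)^{n/2}v\,dz .$$
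We must show that $\mathcal J$ has bounded mass, apart from the term (2.2).

**Decomposition.** The regions $r\lesssim1/\lambda$ and $r\gtrsim\lambda$ have bounded mass by direct integration. Split the rest dyadically, $r\sim\rho$, and put
$$\rho_*=\min(\rho,1),\qquad\varepsilon=\rho_*/\rho,\qquad\mu_\rho=\lambda\rho_*^2/\rho\gtrsim1 .$$
Only boundedly many $\rho\gtrsim1$ occur, and they are comparable to $L$.

Fix constants $1\gg s_0\gg\delta_1\gg\delta_2\gg s_1\gg\delta$. Cut each dyadic piece into boundedly many patches of diameter $\delta\rho_*$, and discard those contained in $\{s<-s_1\}$. After rescaling by $\rho_*$, a patch contributes $\mu_\rho^{n/2}\int e^{i\tau\Phi}av$, where $a$ is a symbol of size one.

Let $\vartheta$ be the value of $|k|$ at the center of the patch. On the patch, $k$ varies by $O(\delta\varepsilon)$. The rescaled derivatives of $\lambda\Phi$ are $O(M)$, with $M=\lambda\rho_*(\vartheta+\varepsilon)\ge\mu_\rho$. There are four cases.

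**Case 1 (no stationary point): $\vartheta\ge\delta_1\varepsilon$, and $|\nabla\Phi|\ge\delta_2\vartheta$ at the center.** If $s>s_1$ on the patch, Lemma 2.2(a) applies. If $|\partial_w\Phi|\gtrsim\delta_2\vartheta$, it applies in the variable $w$.

Otherwise $|Y\Phi|\gtrsim\delta_2\vartheta$ and $|s|\le2s_1$, so (2.4) forces $\vartheta\gtrsim\delta_2$. Each integration by parts in $s$ then gains $(\lambda\min(\rho_*,\lambda^{-1/3}))^{-1}\lesssim\mu_\rho^{-2/3}$. In all these situations the mass is $O(\mu_\rho^{-1})$, which is summable in $\rho$.

**Case 2 (definite Hessian): $\vartheta\ge\delta_1\varepsilon$, $|\nabla\Phi|<\delta_2\vartheta$ at the center, and either $\rho\le1$, or $q>0$, or $\vartheta\ge C_1/\rho$.** Here $C_1$ is a large constant, and $|q|\sim\vartheta$.

Suppose $\rho\le1$. By (2.4), $q-2s=O(\delta_2)$. As the patch was not discarded, both $s$ and $e_2\cdot\nu=q-s$ are $\gtrsim\delta_1$. Thus $v$ is a symbol of size one, and $\operatorname{Hess}\Phi\gtrsim1/\rho$. By Lemma 2.2(b) the mass is bounded. Convexity gives $r\,e_2\cdot\nu\le\operatorname{dist}(x,\Theta)\le r$, so only boundedly many $\rho$ occur.

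Suppose $\rho>1$. By (2.5) the Hessian is definite, of size $\vartheta$. Lemma 2.2(b) applies on $|s|\gtrsim M^{-1/2}$. On $|s|\lesssim M^{-1/2}$ we apply it in $w$ and integrate trivially in $s$. The mass is $O((\mu_\rho/M)^{n/2})=O(1)$.

**Case 3 (the edge of the shadow): $\vartheta<\delta_1\varepsilon$.** Suppose first that $s>s_0$ on the patch. Then $e_2\cdot\nu<-s_0/2$. Since $x\notin\Theta$, this forces $r\gtrsim s_0$. Moreover $\operatorname{Hess}\Phi\gtrsim s_0^2/\rho$, and Lemma 2.2(b) concludes.

Suppose now that $|s|\le2s_0$. Then $e_2=Y+O(s_0)$ is transversal to the level sets of $s$, so $\partial_w^2\Phi\sim1/\rho$. For each $s$ there is a unique critical point $z(s)$ in $w$ within $O(\delta_1\rho_*)$ of the patch. Put $\varphi(s)=\Phi(z(s))$. Stationary phase in $w$ leaves
$$(\lambda/\rho)^{1/2}\int e^{i\tau\varphi(s)}\tilde v(s,\tau)\,ds ,\tag{2.7}$$
where $\tilde v$ is a symbol of size $\sigma(1+\lambda^{1/3}s_-)^{-N}$ at scale $l=\min(\sigma,\rho_*)$.

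The part $s\lesssim\lambda^{-1/3}$ of (2.7) has mass $O(\min_\pm(\lambda^{1/3}\rho)^{\pm1/2})$, which is summable. We cut the rest into dyadic pieces $s\sim\sigma$.

The vector $\dot z=dz/ds$ is a symbol of size one at scale $\rho_*$. Differentiating $\partial_w\Phi=0$ and using (2.5) gives $\Pi_2\dot z\cdot U=O(\delta_1|U|)$ for $U$ tangent to the level sets of $s$. Hence $\dot z=Y/(Ys)+O(s_0)$. Consequently
$$a_1:=-\frac{\dot z\cdot e_1}R\sim\frac1R,\qquad a_2:=-\frac{\dot z\cdot e_2}r\sim\frac1\rho .$$
On the curve, $\nabla\Phi=\varphi'\nabla s$. So (2.4) gives the factorization
$$\varphi'=c(s)\,q\,\tilde q,\qquad\tilde q=2s-q,\tag{2.8}$$
where $c\sim1$ is a symbol at scale $\rho_*$. Differentiating $q=-k\cdot\nu$ gives
$$q'=sa_1+(s-q)a_2-\varphi'\,\mathrm{II}(\nabla s,\dot z)=(a_1+a_2)s+b(s)q,\tag{2.9}$$
where $b$ is a symbol of size $1/\rho_*$ at scale $\rho_*$.

On a piece, let $Q=\sup|q|+l\sigma/\rho$. By (2.9), $q$ is a symbol of size $Q$ at scale $l$. By Gronwall's lemma, $Q\lesssim|q(s)|+l\sigma/\rho$ at every point of the piece. Thus $\varphi'$ is a symbol of size $Q(\sigma+Q)$, and the large parameter of the piece is
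$$\lambda lQ(\sigma+Q)\ge M_0:=\lambda l^2\sigma^2/\rho .$$
The trivial bound for its mass is $M_0^{1/2}$.

Assume that $|\varphi'|\ll Q(\sigma+Q)$ at some point. Then one of the two factors in (2.8) is small there.

- If $|q|\ll Q$, then $Q\sim l\sigma/\rho$, $\tilde q\sim\sigma$ and $q'\sim\sigma/\rho$.
- If $|\tilde q|\ll\sigma+Q$, then $q\sim Q\sim\sigma$, and $\tilde q'=2-sa_1+(s-\tilde q)a_2+O(\delta_1)\sim\sigma/l$.

In both cases $\varphi''\sim Q(\sigma+Q)/l$ at that point. Lemma 2.2(b) then bounds the mass of the piece by a constant.

Moreover, $\varphi'$ vanishes within a distance $\ll l$ of that point. At this zero, $s>0$ and $k=-q\nu$ with $q\ge0$. Hence $z(s)$ minimizes the convex function $\Phi$ on $\Theta$. There is at most one such minimizer on the lit part of $\Gamma$: the reflection point, or the point where $[y,x]$ enters $\Theta$. So only boundedly many pieces are of this kind.

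Every other piece has mass $O(\min_\pm M_0^{\pm1/2})$, by Lemma 2.2(a). To sum these, let $\bar x$ be the point of $\Gamma$ nearest to $x$. For small $\rho$ we have $\bar x=z+rY+O(s_0r+r^2)$, and therefore $s(z)-s(\bar x)\sim\rho$. Every pair $(\sigma,\rho)$ that occurs thus satisfies
$$\rho\sim L,\qquad\text{or}\quad\sigma\sim\rho,\qquad\text{or}\quad\max(\sigma,\rho)\sim|s(\bar x)| .$$
These pairs form boundedly many sequences, along each of which $M_0$ varies geometrically. The sum is bounded.

**Case 4 (the Poisson spot): the remaining patches.** Here $\rho\sim L$, $q\sim-1/L$, and $Lk$ is bounded in $C^\infty$. If $s>s_1$ on the patch, (2.4) gives $Y\Phi\gtrsim1/L$, and Lemma 2.2(a) applies. Otherwise we integrate (2.4) in $s$:
$$\Phi(s,w)-\Phi(0,w)=L^{-1}s^2b_2+L^{-2}s\,b_1,$$
where $b_1,b_2\sim-1$ are bounded in $C^\infty$. The patch has the form (2.2), with
$$A(w,\tau)=\mu\int e^{i\tau(\Phi(s,w)-\Phi(0,w))}a\,v\,ds .\tag{2.10}$$
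It remains to bound $A$. Note that $\mu=\lambda^{2/3}Z$.

If $Z\lesssim1$, set $s=\mu^{-1/2}S$. The phase becomes $\frac\tau\lambda(b_2S^2+Z^{3/2}b_1S)$, and $\mu^{1/2}v=O(1+|S|)$. The part $|S|\lesssim1$ is bounded. The dyadic parts with $|S|\gg1$ are nonstationary and contribute $O(|S|^{-N})$. Derivatives in $(w,\tau)$ cost only powers of $S$.

If $Z\gg1$, use dyadic pieces $\sigma\sim\lambda^{-1/3}S$, $S\ge1$. On such a piece the phase is a symbol of size $M'=S^2Z+SZ^2$. If $s>0$ or $|s|\ll1/L$, (2.4) shows that it is nonstationary with parameter $M'$. On the other pieces $s<0$ and $S\gtrsim Z$, so $M'\lesssim S^3$ and $v=O(\sigma S^{-N})$. Each piece is therefore a symbol of size $\mu\sigma^2(M')^{-N}$. Their sum is $O(Z^{-N})$.

This proves Proposition 2.3 when one point is away from the boundary.

**Remark 2.4.** By (2.6) and dominated convergence of the dyadic sum, as $Z\to0$ and $\mu\to\infty$,
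$$A=c_d\,a(0,w,\tau)\int_0^\infty e^{i\frac\tau\lambda b_2(0,w)S^2}S\,dS+o(1).$$
This oscillatory integral equals $i\lambda/(2\tau b_2)$. Hence, for small $Z$ and large $\mu$, the total amplitude satisfies $|A|\gtrsim1$ at each point of $\mathcal C_y$ near which all patches belong to Case 4.

### 2.4. The case where both points are close to the boundary

We show that each $z_0\in\Gamma$ has a neighborhood $U$ such that $\tau^{2-d}\operatorname{Im}(G-G_0)$ is admissible on $U\times U$. This suffices. Indeed, the part of a ray within distance $c_0$ of $\Theta$ has diameter $O(\sqrt{c_0})$. So for small $c_0$, either two points of this collar lie in a common $U$, or $G(x,y)$ is negligible by (D1).

Let $S^\pm f=\int_\Gamma G_0^\pm(\cdot,z)f(z)\,dz$, where $G_0^+=G_0$ and $G_0^-=\overline{G_0}$. Then $G-G_0$ is the kernel of $-P^+(S^-)^*$. By (D1), boundary data supported away from $z_0$ contribute negligibly on a small enough $U$. We can thus insert between the two factors a cutoff near $z_0$. We split it into semiclassical pseudodifferential cutoffs $Q$ to the elliptic region, the hyperbolic region, and small neighborhoods of glancing points.

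**The elliptic and hyperbolic parts.** In the elliptic region $P^+Q$ and $P^-Q$ have the same parametrix. Also $Q$ annihilates the trace of $G_0^+-G_0^-$, up to a negligible term, since that kernel is a superposition of plane waves. So the imaginary part of this contribution is negligible.

In the hyperbolic region, geometrical optics gives a kernel $\tau^{d-2}\int e^{i\tau\psi}a\,d\eta$, with $a$ a symbol of size one compactly supported in $|\eta|<1$. Put $H=x_d+y_d$ and $T'=|x'-y'|+H$, using geodesic coordinates on $\Gamma$ centered at $z_0$. For small $U$, the function $\psi/T'$ is close in $C^\infty$ to
$$\big((x'-y')\cdot\eta+H\sqrt{1-|\eta|^2}\big)/T' .$$
By Lemma 2.2(b), this part is $T'$-admissible.

**The glancing part.** We first compute $S^\pm$; compare [G]. Take $f$ microlocalized near the glancing point. Consider the function equal to $\tau^{n/2}\int m_{A_\pm}\mathrm{Ai}(-\tau^{2/3}\alpha)f\,d\eta$ outside $\Theta$, and to $\tau^{n/2}\int m_{\mathrm{Ai}}A_\pm(-\tau^{2/3}\alpha)f\,d\eta$ inside. The two traces agree.

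By (2.3), the exterior part extends to an outgoing or incoming solution, according to the sign. Inside, $\zeta\ge-\alpha$. Where $\zeta>0$, the product of Airy functions is $O(e^{-c\tau\min(\zeta,|x_d|)^{3/2}})$, so the errors in (D3) are negligible. The interior part is also negligible outside a small neighborhood of $z_0$. In $x_d$ this follows from the exponential decay. In $x'$ it follows by integration by parts in $\eta$, since the Airy phases have small gradients.

By the Wronskian identity, the normal derivative jumps by a nonzero constant times $\tau^{2/3}J_1f$. Here $J_1$ is defined like $J$, with the elliptic symbol $a\partial_\nu\zeta+\tau^{-1}\partial_\nu b$. Uniqueness for the radiating Helmholtz equation in $\mathbb R^d$ now gives, modulo negligible terms,
$$S^\pm J_1f=c_\pm\tau^{\frac n2-\frac23}\int m_{A_\pm}\,\mathrm{Ai}(-\tau^{2/3}\alpha)f\,d\eta\quad\text{in }\Omega\cap U .$$

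Write $Q=JBJ_1^*$. The operator $B$ is pseudodifferential, so $Bf(\eta)=\int b_0(\eta,\upsilon,\tau)f(\eta+\upsilon/\tau)\,d\upsilon$ with $b_0$ Schwartz in $\upsilon$. With $\eta'=\eta+\upsilon/\tau$, the kernel of $\tau^{2-d}P^+Q(S^-)^*$ is
$$c\,\tau^{1/3}\iint\frac{m_{A_+}(x,\eta)}{A_+(-\tau^{2/3}\alpha)}\;\frac{\overline{m_{A_-}(y,\eta')}}{A_+(-\tau^{2/3}\alpha')}\;(A_+\mathrm{Ai})(-\tau^{2/3}\alpha')\,b_0\,d\eta\,d\upsilon .$$

We decompose dyadically, $|\alpha|+\lambda^{-2/3}\sim\sigma^2$, and use symbols with respect to $\sigma^2\partial_\alpha$ and $\partial_\xi$. We may restrict to $|\upsilon|\le\lambda^{1/10}$. Replacing $\eta'$ by $\eta$ in the phases then multiplies the amplitude by a symbol of polynomial growth in $\upsilon$, so $\upsilon$ can be integrated out.

By Section 6.1 we are left with integrals $\int e^{i\tau\psi}a\,d\alpha\,d\xi$ of four types. For each we give the phase, the size $\mathfrak a$ of the amplitude, and a number $D$. Put $g(x)=\frac23\big((\alpha+cx_d)^{3/2}-\alpha^{3/2}\big)$.

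- **Type 0:** $\alpha\sim\sigma^2$ and $\psi=\theta(x)-\theta(y)+g(x)+g(y)$. Here $\mathfrak a=(\sigma+\sqrt{x_d})^{-1/2}(\sigma+\sqrt{y_d})^{-1/2}$ and $D=H/(\sigma+\sqrt H)$.
- **Type 1:** the same, with $\frac43\alpha^{3/2}$ added to $\psi$, and $D=\sigma+\sqrt H$.
- **Type 2:** $\alpha\lesssim\lambda^{-2/3}$ and $x_d,y_d\le\lambda^{-2/3}$. Here $\psi=\theta_0(x')-\theta_0(y')$, $\mathfrak a=\sigma^{-1}$ and $D=0$.
- **Type 3:** $\alpha\lesssim\lambda^{-2/3}$ and $\max(x_d,y_d)>\lambda^{-2/3}$. The phase is as in Type 0, with $g(x)$ replaced by $\frac23(cx_d)^{3/2}+\alpha(cx_d)^{1/2}$ if $x_d>\lambda^{-2/3}$ and by $0$ otherwise, and likewise for $y$. Here $\mathfrak a=\sigma^{-1}(\lambda\sigma^3)^{-1}(\lambda^{2/3}H)^{-1/4}$ and $D=\sqrt H$.

The eikonal equations give $\theta=\theta_0+O(x_d^2)$ and $|\nabla\theta_0|^2=1-\alpha c^2$. So for every type,
$$\psi=\theta_0(x')-\theta_0(y')+E,$$
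where $E$ is a symbol of size $D(\sigma^2+H)$, and $\partial_\alpha E\sim D$ is a symbol of size $D$. The trivial bound for the mass of a piece is $\mathfrak a\sigma^2\lesssim\sigma$.

We prove $T$-admissibility with $T=|x'-y'|$. Fix a large constant $C_2$, and then take the neighborhoods small enough that $C_2(\sigma^2+H)\ll1$.

*Pieces with $T<C_2D(\sigma^2+H)$.* Here $\partial_\alpha\psi\sim D$, so the mass is $O(\sigma(1+\lambda\sigma^2D)^{-N})$. Since $\lambda\sigma^3\gtrsim1$, we have
$$\lambda T+\lambda|\psi|\lesssim\lambda D(\sigma^2+H)\lesssim(1+\lambda\sigma^2D)^3 .$$
The sum of these pieces is therefore $T$-admissible.

*Pieces with $T\ge C_2D(\sigma^2+H)$.* Now $|\psi|\lesssim T$, and we may assume $\lambda T\ge1$. As a function of $\xi$, $\psi/T$ is close to $\omega\cdot\nabla\theta_0(z_0,(0,\xi))$, where $\omega=(x'-y')/T$. The map $\xi\mapsto\nabla\theta_0(z_0,(0,\xi))$ parametrizes a small piece of the unit sphere.

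If $\omega$ is not close to $\pm\nabla\theta_0(z_0,0)$, Lemma 2.2(a) in $\xi$ concludes. Otherwise there is a nondegenerate critical point in $\xi$. Stationary phase yields the factor $(\lambda T)^{-(n-1)/2}$ and a phase $\psi_c(\alpha)$ with
$$\psi_c'=\mp\tfrac12c^2T(1+o(1))+\partial_\alpha E,\qquad\psi_c''=\partial_\alpha^2E+O(T+D^2/T).$$
The corresponding symbol estimates hold as well. We need the remaining integrals in $\alpha$ to have total mass $O((\lambda T)^{-1/2})$.

If $D\not\sim T$, then $|\psi_c'|\sim T+D$, and $\sum_\sigma\sigma(1+\lambda\sigma^2T)^{-1}\lesssim(\lambda T)^{-1/2}$. For Type 3 with $D\sim T$, the trivial bounds sum to $O(\lambda^{-1/3}(\lambda^{2/3}T^2)^{-1/4})=O((\lambda T)^{-1/2})$.

For Types 0 and 1, the condition $D\sim T$ defines an interval of $\alpha$. On it we have, respectively,
$$-\psi_c''\sim K:=\frac D{\sigma(\sigma+\sqrt H)},\qquad\psi_c''\sim K:=\frac1{\sigma+\sqrt{x_d}}+\frac1{\sigma+\sqrt{y_d}} .$$
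In both cases $\psi_c''$ is a symbol of size $K\gg T$, and $\mathfrak a^2\lesssim K/T$. Put $M=\lambda\sigma^4K$, which grows geometrically with $\sigma$. The trivial bound is $O((\lambda T)^{-1/2}M^{1/2})$, so Lemma 2.2 bounds each piece by $O((\lambda T)^{-1/2})$.

Since $\psi_c'$ is monotone, $|\psi_c'|\gtrsim\sigma^2K$ on all but boundedly many pieces. On those, Lemma 2.2(a) gives the summable bound $(\lambda T)^{-1/2}\min_\pm M^{\pm1/2}$. This completes the glancing part.

### 2.5. Small frequencies

Let $\tau$ be bounded. As in [CK, Chapter 3], write
$$u(x,\omega,\tau)-e^{i\tau x\cdot\omega}=\int_\Gamma(\partial_{\nu_z}G_0-iG_0)(x,z)f(z)\,dz .$$
The equation for $f$ is Fredholm of the second kind on $C(\Gamma)$. It is injective for every $\tau\ge0$. Indeed, a null solution gives a potential that vanishes in $\Omega$; at $\tau=0$ this uses $d\ge3$. The jump relations and Green's formula in $\Theta$ then show that $i\int|f|^2$ is real, so $f=0$.

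The operator is norm continuous down to $\tau=0$, and its derivatives $(\tau\partial_\tau)^j$ are bounded. Hence
$$u=e^{i\tau x\cdot\omega}+e^{i\tau|x|}b(x,\omega,\tau),$$
where $b$ is a symbol in $(\omega,\tau)$ of size $(1+\tau|x|)^{-n/2}$.

Insert this in $\tau^{2-d}\operatorname{Im}G=c\int u(x,\omega)\overline{u(y,\omega)}\,d\omega$ and use stationary phase in the cross terms. Apart from the free kernel, we get terms $e^{i\tau(\pm|x|\pm|y|)}$ times symbols of size $(1+\lambda|x|)^{-n/2}(1+\lambda|y|)^{-n/2}$. These are $(|x|+|y|)$-admissible. Proposition 2.3 is proved. ∎

## 3. Proof of Theorem 1.4

### 3.1. The dispersive estimates

The functions (1.3) are Morse for large $|p|$. For bounded $|p|$, transported to spheres by the Gauss map, they form a compact family that depends continuously on $\Theta$. So the hypothesis is open, by Lemma 6.2.

By Lemma 2.1 it remains to estimate the contribution of $\mathcal P$. If $L$ is bounded, the factor $Z^{-N}$ makes $\mathcal P$ admissible. Let $L$ be large, put $e=(x-y)/|x-y|$, and let $\pi$ be the projection on $e^\perp$. The conditions in Proposition 2.3 give
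$$x=p+L_2e,\qquad y=p-L_1e,\qquad p\in e^\perp,\quad|p|\lesssim1,\quad L_2\sim L,\quad L_1\sim T .$$
By Taylor's formula, in $C^\infty(\Gamma)$,
$$L(\Phi-|x-y|)=\frac L2\Big(\frac1{L_1}+\frac1{L_2}\Big)|\pi z-p|^2+O(1/L).\tag{3.1}$$
The contour $\mathcal C_y$ is $O(1/L)$-close in $C^\infty$ to $\{e\cdot\nu=0\}$, and $\pi$ maps the latter diffeomorphically onto $\partial D_e$.

By Lemma 6.2, the integral in (2.2) is $O(\mu^{-\gamma}(1+Z)^{-N})$. Since $\mu=\lambda^{2/3}Z$,
$$|\mathcal P|\lesssim(\lambda T)^{-n/2}\lambda^\beta,\qquad\beta=(d-3-2\gamma)/3 .$$
This gives (1.1) for $|t|\lesssim T$. For $|t|\gg T$ we integrate by parts in $\tau$.

For the Schrödinger flow, the phase $t\tau^2\pm\tau\Phi$ is nonstationary unless $\lambda\sim T/|t|$. The nonstationary frequencies contribute $O(\lambda^d(1+|t|\lambda^2)^{-d})$ each, and these bounds sum to $O(|t|^{-d/2})$.

For the boundedly many remaining dyadic $\lambda$, stationary phase in $\tau$ gains $(\lambda T)^{-1/2}$. It replaces $\tau\Phi$ by
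$$\frac{\Phi^2}{4|t|}=\mathrm{const}+\frac{|x-y|}{2|t|L}\Big(L(\Phi-|x-y|)+O(L^{-2})\Big).$$
The coefficient of the bracket is $\sim\mu$, so Lemma 6.2 applies again. We obtain $\lambda^d(\lambda T)^{-d/2}\lambda^\beta\sim\lambda^\beta|t|^{-d/2}$. This proves (1.2). When $\beta=0$ it also proves the estimate without frequency cutoff.

### 3.2. The counterexamples

After rescaling $\lambda=1/h$ by a constant, we may assume $\chi(1)\ne0$. Fix a small $Z>0$, and set
$$L=\lambda^{1/3}/Z,\qquad\mu=\lambda/L,\qquad x=p+Le,\qquad y=p-Le,$$
with $p\in e^\perp$ near $p_0$. For this symmetric position the terms of order $L^{-2}$ cancel:
$$\Phi=2L+|\pi z-p|^2/L+O(L^{-3}).$$
The map $\pi|_\Gamma$ folds along $\{e\cdot\nu=0\}$. Hence $\mathcal C_y$ can be parametrized by $w\in\partial D_e$ with $\pi z=w+O(L^{-2})$. Both errors are bounded in this way in $C^\infty$ with respect to $(w,p)$. Since $\lambda L^{-3}=Z^3$, they can be put in the amplitude.

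At $(w_0,p_0)$ we have $k=2\ell\nu_0/L+O(L^{-2})$. If $\delta_1$ is small and $C_1$ is large, all patches near this point belong to Case 4. We use the same patches for all $p$ near $p_0$. Then $A$ is also a symbol in $p$, and Remark 2.4 gives $|A|\gtrsim1$ at $(w_0,p_0,\tau=\lambda)$.

Put $\phi(w)=|w-p_0|^2-\ell^2$. For both flows we reduce to the integral
$$F(p)=\iint e^{i\mu\varrho(\phi(w)-2(w-w_0)\cdot(p-p_0))}\tilde A(w,p,\varrho)\,dw\,dm(\varrho).$$
Here $m$ is a probability measure supported near $\varrho=1$, and $\tilde A$ is bounded in $C^\infty$ with $|\tilde A(w_0,p_0,1)|\gtrsim1$.

- For the Schrödinger flow, take $t=-1/\mu$. Stationary phase in $\tau$ gives $F$, up to a unimodular factor, with $m=\delta_{\varrho=1}$.
- For the wave flow, take $-t=2L+|w_0-p|^2/L+t'/\lambda$ and $\varrho=\tau/\lambda$. Average over $t'$ against a Schwartz function whose Fourier transform is a nonnegative bump at $\varrho=1$. The range $|t'|>\mu$ is negligible.

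In both cases the contribution of $\overline{\mathcal P}$ is nonstationary in $\tau$, and the admissible part obeys the free bound. So either of (1.1) and (1.2), with an exponent $\beta'\ge0$, implies
$$\mu^{\frac{d-3}2}|F(p)|\lesssim\lambda^{\beta'}\quad\text{for }p\text{ near }p_0 .\tag{3.2}$$

Let $b\ge0$ be a bump adapted to a box in $e^\perp$ centered at $0$. The box has side $c\mu^{-\kappa_j}$ along $u_j$ and side $c$ along $\nu_0$, with $c$ small. Write $b(u)=\int e^{-2i\mu u\cdot p'}\check b(p')\,dp'$. Since $\kappa_j\le\frac12$, we have $\int|p'|^N|\check b|\,dp'\lesssim\mu^{-N/2}$.

Integrate $F(p_0+p')$ against $\check b$, and expand $\tilde A$ in $p'$ to high order. Values of $p'$ away from $0$ are negligible. The leading term is
$$\iint e^{i\mu\varrho\phi(w)}\,b(\varrho(w-w_0))\,\tilde A(w,p_0,\varrho)\,dw\,dm(\varrho).$$
On the support, $\mu|\phi|$ is small and $\tilde A$ is nearly constant. So this term has size $\mu^{-\sum\kappa_j}$. The other terms involve derivatives of $b$, have the same support, and are smaller by a factor $O(\mu^{-1/2})$.

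Hence $\sup|F|\gtrsim\mu^{-\sum\kappa_j}$. Since $\mu\sim\lambda^{2/3}$, (3.2) gives $\beta'\ge(d-3-2\sum\kappa_j)/3$. ∎

## 4. Proof of Theorem 1.1

The shadow of the ellipsoid is $D_e=\{B^{-1}w\cdot w\le1\}$, where $B$ is the compression of $\operatorname{diag}(a_j^2)$ to $e^\perp$. Its eigenvalues interlace: $a_j^2\le b_j\le a_{j+1}^2$. An eigenvalue of multiplicity $j$ therefore forces $j-1$ equal middle semi-axes. So every eigenvalue of $B$ has multiplicity at most $m+1$.

**The upper bound.** We check Theorem 1.4(1) with $\gamma=(d-2-m)/2$. At a critical point of corank $j$, the nondegenerate directions give decay $(d-2-j)/2$, by Lemma 6.1. It remains to show that the reduced function has uniform decay $(j-m)/2$ whenever $j>m$.

Let $w$ be a critical point of (1.3). Then $w-p=\ell\mathbf n$ for some $\ell\in\mathbb R$, where $\mathbf n=B^{-1}w$. Put $\mathsf H=I-\ell B^{-1}$. For $w+v\in\partial D_e$,
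$$2\mathbf n\cdot v+B^{-1}v\cdot v=0,\qquad|w+v-p|^2-|w-p|^2=\mathsf Hv\cdot v .\tag{4.1}$$
The kernel of the Hessian is $\mathcal K=\{v\perp\mathbf n:\mathsf Hv\in\mathbb R\mathbf n\}$. Let $V=\ker\mathsf H$, so that $\dim V\le m+1$.

If $\mathbf n\not\perp V$, then $\mathcal K=V\cap\mathbf n^\perp$ and $j\le m$. Otherwise write $\mathbf n=\mathsf Hg$ with $g\perp V$. Then $j\le\dim V+1$, so we may assume $V\ne0$. In particular $\ell>0$, and $B^{-1}=1/\ell$ on $V$.

*The case $g\cdot\mathbf n\ne0$.* Here $\mathcal K=V$, and only $j=m+1\ge2$ matters. Write $v=u+u'+\varsigma g$, with $u\in V$ and $u'\in V^\perp\cap\mathbf n^\perp$. By (4.1) the phase is
$$\mathsf Hu'\cdot u'+(g\cdot\mathbf n)\varsigma^2,\qquad\varsigma=-\frac{B^{-1}v\cdot v}{2g\cdot\mathbf n}.$$
The reduced function is $c|u|^4+O(|u|^5)$ with $c\ne0$. Restrict it to a plane and apply Corollary 6.4(a). This gives decay $\frac12$.

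*The case $g\cdot\mathbf n=0$.* Here $\mathcal K=V\oplus\mathbb Rg$. By (4.1), the cubic term of the phase at $u+zg\in\mathcal K$ is
$$-z\big(|u|^2/\ell+z^2B^{-1}g\cdot g\big).$$
If $j=m+1$, restrict $u$ to a line. We get a singularity $D_4$, which has decay at least $\frac12$. If $j=m+2$, restrict $u$ to a plane. Corollary 6.4(b) then gives decay $1$.

This proves (1).

**The lower bound.** Suppose $a_{i+1}=\dots=a_{i+m}=\ell$, with $i\ge1$ and $i+m\le d-1$. In the plane of the axes $i$ and $i+m+1$ there is a unit vector $g$ with $\sum a_j^2g_j^2=\ell^2$. Choose $e\perp g$ in this plane.

Then $B=\ell^2$ on the $(m+1)$-dimensional space $V$ spanned by $g$ and the $m$ equal axes. The $m$-sphere $V\cap\partial D_e$ consists of critical points of $|w|^2$. More precisely, $|w|^2-\ell^2=O(\operatorname{dist}(w,V)^2)$ on $\partial D_e$.

Apply Theorem 1.4(2) with $p_0=0$, with $m$ exponents $\kappa_j$ equal to $0$ and the others equal to $\frac12$. The loss is at least $(m-1)/3$. ∎

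## 5. Proof of Theorem 1.2

Let $\mathfrak h$ be the support function of $\Theta$, homogeneous of degree one. For a unit vector $\nu$, let $\mathcal R(\nu)$ and $C(\nu)$ be the restrictions to $\nu^\perp$ of $\mathfrak h''(\nu)$ and $\frac16\mathfrak h'''(\nu)$. The eigenvalues of $\mathcal R$ are the principal radii of curvature.

The support function of $D_e$ is $\mathfrak h|_{e^\perp}$. Near its point $w_0$ with normal $\nu\perp e$, write $\partial D_e=\{w_0+u-F(u)\nu\}$. Then $F$ is the Legendre transform of $\xi\mapsto\mathfrak h(\nu+\xi)-w_0\cdot(\nu+\xi)$ on $\{e,\nu\}^\perp$. Let $\mathcal R_e$ be the compression of $\mathcal R$ to this space. For $p=w_0-\ell\nu$,
$$|w-p|^2-\ell^2=|u|^2-2\ell F+F^2=(I-\ell\mathcal R_e^{-1})u\cdot u+2\ell\,C(\mathcal R_e^{-1}u)+O(|u|^4).\tag{5.1}$$
So the kernel of the Hessian is $\ker(\mathcal R_e-\ell)$. On this kernel the cubic term is a nonzero multiple of $C$.

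### 5.1. Dimensions three and four

For $d=3$, take $\gamma=0$ in Theorem 1.4.

For $d=4$, the triples $(e,\nu,\ell)$ with $\ell>0$ form a manifold of dimension $6$. By (5.1), the jet of the phase, in orders at least two, is a submersive function of the jet of $\mathfrak h$ at $\nu$.

Among critical jets in two variables, those with Milnor number at least $8$ form a semialgebraic set of codimension $7$. All the others are simple [AGV]. Apply parametric transversality to polynomial perturbations of $\mathfrak h|_{\mathbb S^3}$. For a dense set of obstacles, all critical points of (1.3) are then simple.

By Lemma 6.1, the open hypothesis of Theorem 1.4(1) holds for these obstacles with $\gamma=\frac12$. This proves (1).

### 5.2. A stable loss for $d\ge5$

Suppose that, for some $(e,\nu,\ell)$, the kernel of the Hessian has dimension three, and that $C$ is linearly equivalent on it to the cuspidal cubic $u_1^2u_3+u_2^3$. Give $u_1,u_2,u_3$ the weights $\frac38,\frac13,\frac14$, and the other variables the weight $\frac12$.

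Every monomial of (5.1) then has weight at least one, including all those of degree four. Theorem 1.4(2) gives a loss of at least
$$\tfrac13\big(d-3-\tfrac{23}{12}-(d-5)\big)=\tfrac1{36}.$$
It remains to realize this configuration stably.

We prescribe the jet of $\mathfrak h$ at a point $\nu_0$. Convexity is no constraint. Adding a large multiple of $|\omega|$ to $\mathfrak h(\omega)$ shifts $\mathcal R$ by a scalar and leaves $C$ unchanged. After rescaling, the resulting obstacle is as close to the ball as we wish.

Choose $\mathcal R(\nu_0)-\ell=\operatorname{diag}(0,0,1,-1,2,3,\dots)$. Let $V$ be its kernel, and $v_\pm$ the unit eigenvectors for $\pm1$. Put $g=v_++v_-$, and take $e$ parallel to $(\mathcal R-\ell)g$. Then $e\perp g$ and $\ker(\mathcal R_e-\ell)=V\oplus\mathbb Rg$.

The cuspidal cubic has three distinct real linear factors on the plane $u_3=-u_2$. We can therefore choose $C(\nu_0)$ cuspidal on $V\oplus\mathbb Rg$, and equal to $\operatorname{Re}(v_1+iv_2)^3$ in orthonormal coordinates on $V$.

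The derivative of $\mathcal R$ in a direction $U$ is $6C(U,\cdot,\cdot)$. With our choice, its traceless part on $V$ is a surjective function of $U$. So the set $\Sigma$ of $\nu$ near $\nu_0$ where the eigenvalue stays double is cut out transversally. It has dimension $d-3\ge2$.

Along $\Sigma$, continue $V$, $\ell$ and $v_\pm$ smoothly. Choose $g\in\operatorname{span}(v_\pm)$ with $(\mathcal R-\ell)g\cdot g=0$, and define $e$ as before. Restricting $C$ to $V\oplus\mathbb Rg$ in a smooth frame gives a map from $\Sigma$ to ternary cubics.

The cuspidal cubics form a submanifold of codimension two. At $u_1^2u_3+u_2^3$, its normal coordinates are the coefficients of $u_3^3$ and $u_2u_3^2$.

Now add to the jet of $\mathfrak h$ a quartic form $\mathcal Q$ on $\nu_0^\perp$. This changes neither $T_{\nu_0}\Sigma$ nor the first derivative of the frame. Up to nonzero constants, it adds to the normal differential of our map the linear map
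$$U\longmapsto\big(\mathcal Q(U,\partial_3,\partial_3,\partial_3),\ \mathcal Q(U,\partial_2,\partial_3,\partial_3)\big).$$
The symmetric form $\mathcal Q(\cdot,\cdot,\partial_3,\partial_3)$ is arbitrary. Choose it to pair a plane of $T_{\nu_0}\Sigma$ nondegenerately with $\operatorname{span}(\partial_2,\partial_3)$, and take it large.

Our map is then transversal to the cuspidal cubics at $\nu_0$. Transversal intersections persist under perturbation of $\mathfrak h$. This proves (2).

### 5.3. Large dimension

Symmetric matrices with an eigenvalue of multiplicity $j$ have codimension $j(j+1)/2-1$. By transversality, on an open dense set of obstacles every multiplicity $j$ of $\mathcal R$ satisfies $j(j+1)\le2d$.

Let $j$ be the largest such multiplicity. By interlacing, the coranks in (5.1) are at most $j'=\min(j+1,d-2)$. Theorem 1.4(1) with $\gamma=(d-2-j')/2$ gives the loss $(j'-1)/3\le\sqrt{2d}/3$.

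Conversely, let $j=\lfloor\sqrt{2d}-\frac32\rfloor$, so that $j(j+1)/2-1\le d-1-j$. Prescribe an eigenspace $V$ of $\mathcal R(\nu_0)$ of dimension $j$. Choose $C(\nu_0)$ so that $U\mapsto C(U,\cdot,\cdot)|_V$ maps $V^\perp\cap\nu_0^\perp$ onto the traceless forms. By transversality, every nearby obstacle has a point with an eigenspace of dimension $j$.

At that point take $e$ orthogonal to $\nu$ and to this eigenspace. Use the weight $\frac13$ on the eigenspace and $\frac12$ on the other variables. Theorem 1.4(2) gives a loss of at least $(j-3)/9\ge\sqrt{2d}/9-1$. This proves (3). ∎

## 6. Appendix

### 6.1. Airy functions

The function $A_+$ has no real zero, and $\mathrm{Ai}$ is a linear combination of $A_+$ and $A_-=\overline{A_+}$. For $t\ge\frac12$, the three functions
$$e^{-\frac23it^{3/2}}A_+(-t),\qquad e^{-\frac23t^{3/2}}A_+(t),\qquad e^{\frac23t^{3/2}}\mathrm{Ai}(t)$$
are elliptic symbols of order $-\frac14$.

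Hence $(A_+\mathrm{Ai})(-t)$ is a symbol of order $-\frac12$ for $t\le2$. For $t\ge\frac12$ it equals $b+e^{\frac43it^{3/2}}b'$, where $b,b'$ are symbols of order $-\frac12$.

Put $\Lambda=A_+(-t-X)/A_+(-t)$ for $X\ge0$. With respect to $\langle t\rangle\partial_t$ and $X\partial_X$, it has the following behavior.

- For $t\ge\frac12$, $\Lambda$ equals $e^{\frac23i((t+X)^{3/2}-t^{3/2})}$ times a symbol of size $(t/(t+X))^{1/4}$.
- For $t\le2$ and $X\lesssim1$, $\Lambda$ is a symbol of size one. Indeed, $\Lambda=\exp\big(-\int_0^X(A_+'/A_+)(-t-X')\,dX'\big)$. The integrand is a symbol of order $\frac12$, whose real part is $\sim|t|^{1/2}$ as $t\to-\infty$.
- For $t\le2$ and $X\gtrsim1$, $\Lambda$ equals $e^{i(\frac23X^{3/2}+tX^{1/2})}$ times a symbol of size $X^{-1/4}\langle t\rangle^{-N}$. For $|t|\le X/2$, expand $(t+X)^{3/2}$ and use the decay of $1/A_+(-t)$. For $t\le-X/2$, use $\Lambda=O(e^{-cX|t|^{1/2}})$. In both ranges, derivatives cost only powers of $\langle t\rangle$.

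In Section 2.4 we use these facts with $t=\tau^{2/3}\alpha$ and $X=\tau^{2/3}cx_d$. The terms with $A_+'$ carry the extra factor $\tau^{-1/3}(A_+'/A_+)(\tau^{2/3}\zeta)$ and obey the same bounds.

### 6.2. Uniform decay of oscillatory integrals

**Lemma 6.1.** *Uniform decay is invariant under changes of coordinates and under multiplication of $\phi$ by a nonzero constant. Moreover:*

1. *at a noncritical point, $\phi$ has uniform decay $\gamma$ for every $\gamma$;*
2. *if the restriction of $\phi$ to a submanifold has uniform decay $\gamma$ at a point, so does $\phi$;*
3. *if the Hessian has rank $j$ and the reduced function given by the splitting lemma has uniform decay $\gamma$, then $\phi$ has uniform decay $j/2+\gamma$;*
4. *a simple singularity $A_k$, $D_k$ or $E_k$ in two variables has uniform decay greater than $\frac12$.*

Items (1)–(3) follow respectively from integration by parts, Fubini's theorem, and stationary phase with parameters. Item (4) is Duistermaat's theorem [D, §4]. The exponent there is $\frac12$ plus the reciprocal of the Coxeter number.

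**Lemma 6.2.** *Let $\mathcal F$ be a set of functions, compact in $C^\infty$. Assume that each has uniform decay $\gamma$ at every point of a compact set $E$. Then (1.4) holds, with fixed $C$ and $N$, for all phases in a neighborhood of $\mathcal F$ and all amplitudes supported in $E$.*

*Proof.* Otherwise there are $\phi_j\to\phi\in\mathcal F$ for which (1.4) fails with $C=N=j$. Pass to a subsequence that converges fast enough. It then lies on a smooth curve $\phi+\sum_j\chi_j(\epsilon)(\phi_j-\phi)$, where the $\chi_j$ are disjoint bumps at $\epsilon=1/j$. Definition 1.3 and a finite partition of unity on $E$ give a contradiction. ∎

**Lemma 6.3.** *Let $P$ be a homogeneous polynomial of degree $q\ge3$ on $\mathbb R^j$, with $\nabla P\ne0$ away from $0$, and let $\gamma\le j/q$. Assume that every polynomial $P+Q$ with $\deg Q<q$ has uniform decay $\gamma$ at every point, unless it is a translate of $P$ plus a constant. Then every $\phi=P+O(|w|^{q+1})$ has uniform decay $\gamma$ at $0$.*

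*Proof.* The $\partial_iP$ are linearly independent. Otherwise $P$ would be constant in some direction, and $\nabla P$ would vanish on a line.

Given a family $\phi_\epsilon$, use the implicit function theorem to move the origin so that its Taylor term of degree $q-1$ is orthogonal to all the $\partial_iP$. Let $Q_1,\dots,Q_{q-1}$ be its Taylor terms of degrees $1,\dots,q-1$. Put $\rho=\max|Q_i|^{1/(q-i)}$, which tends to $0$ with $\epsilon$.

On dyadic shells $|w|\sim r$ with $C\rho\le r\ll1$, the phase is nonstationary. These shells contribute
$$\sum_rr^j(1+\mu r^q)^{-N}\lesssim\mu^{-\gamma}.$$

On $|w|\le C\rho$, rescale by $\rho$. The functions $\rho^{-q}(\phi_\epsilon(\rho w)-\phi_\epsilon(0))$ approach a compact set of polynomials $P+Q$, with $Q\ne0$, $Q(0)=0$ and $Q_{q-1}\perp\partial_iP$. None of these is a translate of $P$ plus a constant. By Lemma 6.2, this region contributes $O(\rho^j(\mu\rho^q)^{-\gamma})=O(\mu^{-\gamma})$. ∎

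**Corollary 6.4.** *Let $u\in\mathbb R^2$ and $z\in\mathbb R$.*

- *(a) A function $|u|^4+O(|u|^5)$ has uniform decay $\frac12$ at $0$.*
- *(b) A function $z(|u|^2+z^2)+O(|(u,z)|^4)$ has uniform decay $1$ at $0$.*

*Proof.* We check the hypothesis of Lemma 6.3 at a critical point of $P+Q$, which we take as the origin.

(a) A nonzero Hessian gives decay $\frac12$. Otherwise the polynomial is $C(u)+|u|^4$ up to a constant, with $C$ cubic. It is a translate of $P$ if $C=0$. If $C\ne0$, the singularity is $D_4$, $D_5$ or $E_6$, according as $C$ has distinct roots, a double root or a triple root. This holds because $|u|^4$ vanishes in no real direction.

(b) Up to a constant, the polynomial is $P$ plus a quadratic form. Rank zero is the case of a translate. Rank at least two gives decay $1$.

Let the rank be one. If the kernel is the plane $z=0$, the reduced function is $c|u|^4+O(|u|^5)$ with $c\ne0$. On any other plane, $P$ is a nonzero linear form times a definite quadratic form, so the reduced singularity is $D_4$. By (a) and Lemma 6.1, the decay is at least $\frac12+\frac12$. ∎
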